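\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linktoc=all,linkcolor=black,citecolor=black}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Cl}{\mathcal{C}}

\title{Nonamenable ferromagnets have non-constant ground states}
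\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wehr and Wasielak showed that covariant ground states of the disordered ferromagnet on $\ZZ^d$ are constant. We prove that this property characterises amenability of unimodular graphs. In particular, every nonamenable Cayley graph has a continuum of ground states, whatever the distribution of the disorder. We also prove the converse of Raoufi's theorem on invariant Gibbs states for sofic graphs, and construct invariant ground states with connected colour classes on groups with Property (T).
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{WW}, Wehr and Wasielak proved that the disordered ferromagnet on $\ZZ^d$, with independent couplings of finite mean, has no translation covariant ground states other than the constant ones. Whether the model has any non-constant ground states at all is a longstanding question, see \cite[Question 1.1]{BGP}. The main purpose of this paper is to answer that question on every nonamenable unimodular graph, and to determine exactly when a covariant example exists.

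The model is the following. Let $G=(V,E)$ be an infinite, connected, locally finite graph with \emph{couplings} $J\colon E\to[0,\infty)$. A \emph{$q$-colouring} is a map $\sigma\colon V\to\ZZ/q\ZZ$, and its formal energy is
\[
H(\sigma)=\sum_{xy\in E}J_{xy}\one[\sigma_x\neq\sigma_y].
\]
The difference $H(\sigma')-H(\sigma)$ is a finite sum when $\sigma$ and $\sigma'$ differ at finitely many vertices, and $\sigma$ is a \emph{ground state} if all these differences are non-negative. Unless we say otherwise $q=2$, which is the Ising model. A non-constant ground state is then the same thing as a cut of $G$ which no finite modification makes cheaper. When $J$ is random, a \emph{covariant ground state} is a way of sampling a ground state given $J$ which commutes with the symmetries of the graph.

For a transitive graph, we write $(X_n)_n$ for an independent simple random walk started at a vertex $o$, and $\rho$ for its spectral radius. Our main result is the following.

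\begin{theorem}[See Theorems \ref{thm:transitive} and \ref{thm:amenable}]\label{thm:main.intro}
Let $G$ be an infinite unimodular transitive graph, for instance a Cayley graph, with independent and identically distributed positive couplings. There is a covariant ground state which is almost surely non-constant if and only if $G$ is nonamenable. In that case there are almost surely a continuum of ground states, and the covariant one can be chosen so that
\[
\PP[\sigma_o\neq\sigma_{X_1}]\geq\frac{1-\rho}{2}.
\]
\end{theorem}

No moment or concentration assumption is made on the couplings, and the bound does not depend on their law. The existence part does not use independence either.

The earlier existence results known to us rely on the geometry of a particular graph. Bassan, Gilboa and Peled \cite{BGP} found non-constant ground states on $\ZZ^d$ for $d\geq4$ when the disorder is sufficiently concentrated. B\"aumler \cite{Bau} treated trees, where the ferromagnet is equivalent to the spin glass. In a planar graph, interfaces are dual to bi-infinite geodesics of first passage percolation, and Benjamini and Tessera \cite{BT} constructed these in hyperbolic graphs. For constant couplings, many states on trees and on hyperbolic tilings were built in \cite{SS,GRS1,GRS2}.

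Theorem \ref{thm:main.intro} has a version for unimodular random networks in the sense of Aldous and Lyons \cite{AL}, where the graph itself is random and may have Cheeger constant zero. The definitions are recalled in Section \ref{sec:prelims}.

\begin{theorem}[See Theorems \ref{thm:network} and \ref{thm:amenable}]\label{thm:network.intro}
An ergodic unimodular random network with positive integrable couplings has an almost surely non-constant covariant ground state if and only if it is nonamenable.
\end{theorem}

There is a parallel problem at positive temperature. Raoufi \cite{Rao}, extending Bodineau's theorem for $\ZZ^d$ \cite{Bod}, showed that on an amenable transitive graph every invariant Gibbs state of the Ising model is a convex combination of the plus and minus states. We prove the converse, throughout the ordered phase, for graphs which are local limits of finite graphs.

\begin{theorem}[See Theorem \ref{thm:gibbs} and Corollary \ref{cor:raoufi}]\label{thm:gibbs.intro}
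Let $G$ be an infinite sofic transitive graph and let $\beta_c(G)<\beta<\infty$. Every $\Aut(G)$-invariant Gibbs state of the Ising model at inverse temperature $\beta$ is a convex combination of the plus and minus states if and only if $G$ is amenable.
\end{theorem}

We do not know how to remove soficity from Theorem \ref{thm:gibbs.intro}, or unimodularity from Theorem \ref{thm:main.intro}. Soficity is not needed at zero temperature.

Under Kazhdan's Property (T) we can also control the topology of the ground state.

\begin{theorem}[See Theorem \ref{thm:kazhdan}]\label{thm:kazhdan.intro}
Let $G$ be a Cayley graph of an infinite group with Property (T), and let $q\geq2$. There is an ergodic invariant random partition of $G$ into $q$ connected sets, each of density $1/q$, which is almost surely a ground state.
\end{theorem}

Invariant connected sets of small density in such graphs were first constructed by Hutchcroft and Pete \cite{HP}. Grabowski, Jard\'on-S\'anchez and Mellick \cite{GJM} obtained them by minimising the boundary of a balanced ergodic partition and recolouring its clusters at random. The proof of Theorem \ref{thm:kazhdan.intro} uses both of these steps. What is new is that every part is connected, and that the partition is a ground state.

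We now sketch the proofs and describe the layout of the paper. It is easy to produce a ground state by minimising the mean energy over covariant colourings, but the minimisers are constant. If one prescribes the densities of the colours, then a local improvement may violate the constraint, and a minimiser need not be a ground state. We instead require the \emph{law} of the colouring to be invariant under rotating the colours. Local improvements can be made so as to commute with this rotation, so the requirement costs nothing. This is the subject of Section \ref{sec:improve}.

Symmetry alone still allows a random constant colouring, which has to be excluded by a spectral gap. In Section \ref{sec:ground} we minimise over factors of iid. On a nonamenable graph, a symmetric factor of iid has many bichromatic edges, and this passes to limits. Theorems \ref{thm:main.intro} and \ref{thm:network.intro} follow. In Section \ref{sec:gibbs} we replace the energy by relative entropy, following Holley \cite{Hol} and Shriver \cite{Shr}, and prove Theorem \ref{thm:gibbs.intro}. In Section \ref{sec:kazhdan} we minimise over all symmetric ergodic colourings, which form a compact set by the theorem of Glasner and Weiss \cite{GW}, and prove Theorem \ref{thm:kazhdan.intro}.

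\section{Preliminaries}\label{sec:prelims}

\subsection{Unimodular random networks}

We refer to \cite{AL} and \cite{LP} for background. A \emph{network} $N$ is an infinite, connected, locally finite simple graph with couplings $J\colon E\to[0,\infty)$. It may carry further marks, which isomorphisms are required to preserve. We write $B_r(x)$ for the ball of radius $r$ about $x$ in the graph metric.

A \emph{unimodular random network (URN)} is a random rooted network $(N,o)$ which satisfies the Mass Transport Principle: for every non-negative Borel function $f$ of doubly rooted networks,
\[
\EE\sum_{x}f(N,o,x)=\EE\sum_x f(N,x,o).
\]
The same then holds for signed $f$, provided that one of the two sides is finite for $|f|$. A property which holds almost surely at the root holds almost surely at every vertex. An URN is \emph{ergodic} if every event which does not depend on the position of the root has probability $0$ or $1$. Its couplings are \emph{integrable} if $\EE\sum_{y\sim o}J_{oy}<\infty$.

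A transitive graph $G$ is \emph{unimodular} if $(G,o)$ satisfies the Mass Transport Principle. With iid couplings, it is then an URN. So is a Cayley graph with any couplings whose law is invariant under the group. We write $P$ for the Markov operator of simple random walk on a transitive graph $G$, and $p_n(x,y)$ for the entries of $P^n$. The operator $P$ is symmetric, and $\rho$ is its norm on $\ell^2(V)$. The graph $G$ is \emph{amenable} if $\inf|\partial F|/|F|=0$, where $F$ ranges over non-empty finite sets of vertices and $\partial F$ is the edge boundary. By Kesten's criterion \cite[Chapter 6]{LP}, it is nonamenable if and only if $\rho<1$.

\subsection{Covariant colourings}

A \emph{covariant $q$-colouring} of an URN is a measurable assignment $N\mapsto\mu_N$ of a probability measure on the $q$-colourings of $N$. It is defined for almost every $N$, does not depend on the root, and commutes with isomorphisms. We usually identify it with a sample $\sigma$ of $\mu_N$. Covariant partitions and labellings are defined in the same way. By conditioning on $N$, one sees that the Mass Transport Principle also holds for functions which depend on a covariant object.

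A covariant colouring is \emph{symmetric} if $\sigma$ and $\sigma+1$ have the same law given $N$. It is a \emph{factor of iid (fiid)} if it is a measurable function, commuting with isomorphisms, of $N$ and of independent uniform labels on the vertices. One label can be split into countably many, so fresh labels are always available.

An URN is \emph{amenable} if for every $\eps>0$ it has a covariant partition into finite sets such that, with probability at least $1-\eps$, the root lies in the same part as all its neighbours. This property is also called hyperfiniteness; see \cite[Section 8]{AL} for equivalent formulations.

We will take limits by means of the following lemma.

\begin{lemma}\label{lem:limit}
Let $(\mu^n)_n$ be a sequence of covariant $q$-colourings. There are finite convex combinations $\bar\mu^n$ of $\mu^n,\mu^{n+1},\dots$, with deterministic coefficients, and a covariant $q$-colouring $\mu$ such that $\bar\mu^n_N\to\mu_N$ weakly for almost every $N$.
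\end{lemma}

\begin{proof}
Represent $(N,o)$ measurably as a network with vertex set $\NN$, as in \cite[Section 2]{AL}, and let $C_1,C_2,\dots$ list the cylinder sets of $(\ZZ/q\ZZ)^\NN$. The random vectors $(2^{-i}\mu^n_N(C_i))_i$ form a bounded sequence in the Hilbert space $L^2(\PP;\ell^2)$. By weak compactness and Mazur's lemma, some convex combinations as in the statement converge in norm. After passing to a subsequence they converge almost surely, so $\bar\mu^n_N$ converges weakly for almost every $N$. Each $\bar\mu^n$ commutes with isomorphisms and ignores the root, so the same is true of the limit.
\end{proof}

We call such a $\mu$ a \emph{limit} of the sequence. Suppose that $f(N,o,\sigma)$ is bounded and that, for each rooted network, it depends on finitely many colours. By the Dominated Convergence Theorem, the expectation of $f$ under a limit lies between the lower and upper limits of its expectations under $\mu^n$.

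\subsection{The Hoeffding decomposition}\label{subsec:hoeffding}

Let $(\xi_v)_{v\in I}$ be a countable family of independent random variables. Every square integrable function $f$ of them has a canonical orthogonal decomposition $f=\sum_S f_S$ over the finite sets $S\subseteq I$. Here $f_S$ depends only on $(\xi_v)_{v\in S}$, and has mean zero in each of these variables. In particular $f_\varnothing=\EE f$, and $f_S$ is orthogonal to $g_T$ for any two functions $f,g$ and any $S\neq T$. We define the \emph{weight} of $v\in I$ in $f$ by
\[
\lambda_f(v)=\sum_{S\ni v}\frac{\|f_S\|_2^2}{|S|}.
\]
The weights sum to $\Var(f)$. If $f$ has mean zero, then two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:weights}
\EE[fg]\leq\sum_{v}\sum_{S\ni v}\frac{\|f_S\|_2\|g_S\|_2}{|S|}\leq\sum_v\sqrt{\lambda_f(v)\lambda_g(v)}.
\end{equation}

\section{Local improvement of symmetric colourings}\label{sec:improve}

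In this section we show that symmetric factors of iid come arbitrarily close to being ground states. Nonamenability plays no role yet.

For a colouring $\sigma$, a vertex $x$ and $r\in\NN$, define the \emph{gain}
\[
g_r(\sigma,x)=\max\{H(\sigma)-H(\sigma+a) : a\colon V\to\ZZ/q\ZZ\text{ vanishes outside }B_r(x)\}.
\]
It is non-negative and non-decreasing in $r$, and $\sigma$ is a ground state if and only if $g_r(\sigma,o)=0$ for all $r$.

\begin{theorem}\label{thm:almost}
Let $(N,o)$ be an URN. For every $r\in\NN$ and $\eps>0$ there is a symmetric fiid $q$-colouring $\sigma$ with $\PP[g_r(\sigma,o)>0]<\eps$.
\end{theorem}

The \emph{energy at a vertex} and the \emph{mean energy} of a covariant colouring are
\[
e(\sigma,x)=\frac12\sum_{y\sim x}J_{xy}\one[\sigma_x\neq\sigma_y]\qquad\text{and}\qquad\En(\sigma)=\EE[e(\sigma,o)].
\]
The mean energy is a standard Lyapunov function for zero-temperature dynamics, see \cite{NNS,BCOTT}. The next lemma is a version of this for updates of whole balls.

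\begin{lemma}\label{lem:improve}
Suppose that the couplings are integrable, and let $r\in\NN$. There is a rule $\Phi_r$ which takes a colouring $\sigma$ and fresh iid labels $U$ to a colouring $\Phi_r(\sigma,U)$, commutes with isomorphisms, and satisfies $\Phi_r(\sigma+1,U)=\Phi_r(\sigma,U)+1$. For every covariant colouring $\sigma$,
\[
\En(\Phi_r(\sigma,U))=\En(\sigma)-\EE\left[\frac{g_r(\sigma,o)}{|B_{2r+2}(o)|}\right].
\]
\end{lemma}

\begin{proof}
Give each vertex $v$ two independent uniform labels $U_v$ and $U'_v$. Call $x$ a \emph{centre} if $U_x$ is the smallest of the labels $U_v$ with $v\in B_{2r+2}(x)$. Distinct centres are at distance more than $2r+2$, so the balls of radius $r+1$ about them are disjoint.

For each centre $x$, consider the functions $a$ which attain the maximum defining $g_r(\sigma,x)$. Regard them as taking values in $\{0,\dots,q-1\}$, and let $a_x$ be the one which minimises $\sum_v a(v)U'_v$. It is almost surely unique. Put
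\[
\sigma'=\Phi_r(\sigma,U)=\sigma+\sum_{x\text{ a centre}}a_x.
\]
Replacing $\sigma$ by $\sigma+1$ changes no energy difference, and so changes no $a_x$. This proves the claim about rotation.

Let each centre $x$ send the signed mass $e(\sigma,y)-e(\sigma',y)$ to every $y\in B_{r+1}(x)$. Among the edges meeting $B_{r+1}(x)$, only those which meet $B_r(x)$ can change state, and these have both ends in $B_{r+1}(x)$. Hence $x$ sends a total of $g_r(\sigma,x)$. Every vertex $y$ receives exactly $e(\sigma,y)-e(\sigma',y)$, from at most one centre, so the transport is absolutely integrable. Given $N$ and $\sigma$, the root is a centre with probability $1/|B_{2r+2}(o)|$. The formula now follows from the Mass Transport Principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:almost}]
Assume first that the couplings are integrable. The uniform iid colouring is a symmetric fiid, and $\Phi_r$ takes symmetric fiid colourings to symmetric fiid colourings. Let $(\sigma^n)_n$ be a sequence of such colourings whose mean energies tend to the infimum over this class. By Lemma \ref{lem:improve},
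\[
\EE\left[\frac{g_r(\sigma^n,o)}{|B_{2r+2}(o)|}\right]\to0.
\]
For a fixed rooted network, $g_r(\cdot,o)$ takes finitely many values. So there is a positive measurable function $c(N,o)$ such that the ratio above is either zero or at least $c(N,o)$. By Markov's inequality, $\limsup_n\PP[g_r(\sigma^n,o)>0]\leq\PP[c(N,o)<\delta]$ for every $\delta>0$. Hence $\PP[g_r(\sigma^n,o)>0]\to0$.

In general, call a vertex $x$ \emph{heavy} if $\sum_{y\sim x}J_{xy}>M$. Choose $M$ so that $B_{r+1}(o)$ contains a heavy vertex with probability less than $\eps/2$. Set the couplings to zero on all edges with a heavy end, keeping the old couplings as marks. The new couplings are integrable, so the first case applies with $\eps/2$. When $B_{r+1}(o)$ contains no heavy vertex, the old and the new couplings give the same value of $g_r(\cdot,o)$.
\end{proof}

\section{Ground states and amenability}\label{sec:ground}

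We now prove the two existence theorems. Neither makes any assumption on the size of the couplings.

\begin{theorem}\label{thm:transitive}
Let $(N,o)$ be an URN whose underlying graph is a fixed nonamenable transitive graph. There is a symmetric covariant ground state $\mu$ such that $\mu_N$ almost surely has no atoms, and
\[
\PP[\sigma_o\neq\sigma_{X_n}]\geq\frac{1-\rho^n}{2}\qquad\text{for all }n\in\NN.
\]
In particular, $N$ almost surely has a continuum of ground states.
\end{theorem}

\begin{theorem}\label{thm:network}
Every nonamenable ergodic URN has a covariant ground state which is almost surely non-constant.
\end{theorem}

In both cases the ground state is a limit of the colourings given by Theorem \ref{thm:almost}. What we have to show is that the interface does not disappear in the limit.

\subsection{The boundary of a symmetric factor of iid}

Let $\sigma$ be a symmetric fiid $2$-colouring, and write $s_x=(-1)^{\sigma_x}$. Given $N$, each $s_x$ is a function of the labels with mean zero and variance one. Its weights, in the sense of Section \ref{subsec:hoeffding}, therefore form a probability measure $\lambda_x$ on $V$. The family $(\lambda_x)_x$ is a function of $N$ which commutes with isomorphisms, and \eqref{eq:weights} reads
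\begin{equation}\label{eq:corr}
\EE[s_xs_y\mid N]\leq\sum_v\sqrt{\lambda_x(v)\lambda_y(v)}.
\end{equation}

The first of the next two propositions is the well-known spectral gap of Bernoulli shifts \cite{KT,LN}. We include the proof since we need it relative to the couplings.

\begin{proposition}\label{prop:gap}
If the underlying graph of $(N,o)$ is a fixed transitive graph, then every symmetric fiid $2$-colouring satisfies $\EE[s_os_{X_n}]\leq\rho^n$ for all $n$.
\end{proposition}

\begin{proof}
Put $h(x)=\sqrt{\lambda_x(o)}$. Sending mass $\lambda_x(v)$ from $x$ to $v$ shows that $\EE\|h\|_2^2=1$. Now send mass $\sum_yp_n(x,y)\sqrt{\lambda_x(v)\lambda_y(v)}$ from $x$ to $v$. By \eqref{eq:corr}, the expected mass leaving the root is at least $\EE[s_os_{X_n}]$. The mass arriving at the root is $\langle h,P^nh\rangle\leq\rho^n\|h\|_2^2$.
\end{proof}

\begin{proposition}\label{prop:boundary}
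If $(N,o)$ is a nonamenable URN, then there is $\kappa>0$ such that for every symmetric fiid $2$-colouring $\sigma$,
\[
\PP[o\text{ has a neighbour of the other colour}]\geq\kappa.
\]
\end{proposition}

\begin{proof}
Given $\sigma$, let $b(N,o)$ be the conditional probability of this event given $(N,o)$. For $y\sim o$, the Cauchy--Schwarz inequality and \eqref{eq:corr} give
\[
\|\lambda_o-\lambda_y\|_1\leq2\bigl\|\sqrt{\lambda_o}-\sqrt{\lambda_y}\bigr\|_2\leq2\sqrt{2-2\EE[s_os_y\mid N]}\leq4\sqrt{b(N,o)}.
\]

We turn the measures $\lambda_x$ into a partition using the exponential clock coupling, see \cite{AS}. Let $(T_v)_v$ be independent exponential variables of mean one, and let $w(x)$ be the almost surely unique vertex $v$ which minimises $T_v/\lambda_x(v)$. If $\lambda_x(v)$ and $\lambda_y(v)$ are positive, then integrating over $T_v$ gives
\[
\PP[w(x)=w(y)=v\mid N]=\left(\sum_u\max\left\{\frac{\lambda_x(u)}{\lambda_x(v)},\frac{\lambda_y(u)}{\lambda_y(v)}\right\}\right)^{-1}\geq\frac{\min\{\lambda_x(v),\lambda_y(v)\}}{\sum_u\max\{\lambda_x(u),\lambda_y(u)\}}.
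\]
With $\delta=\frac12\|\lambda_x-\lambda_y\|_1$, the sum of the right hand side over $v$ is $(1-\delta)/(1+\delta)\geq1-2\delta$. Thus $\PP[w(x)\neq w(y)\mid N]\leq\|\lambda_x-\lambda_y\|_1$.

The fibres of $w$ form a covariant partition. They are almost surely finite, because $\EE|w^{-1}(o)|=1$ by the Mass Transport Principle. The probability that the root has a neighbour in another fibre is at most
\[
\EE\min\left\{1,\ 4\deg(o)\sqrt{b(N,o)}\right\}.
\]
If there were no $\kappa$ as in the statement, then $b$ would tend to zero in probability along some sequence of colourings. The last expectation would tend to zero too, and $(N,o)$ would be amenable.
\end{proof}

\subsection{Existence of non-constant ground states}

By Theorem \ref{thm:almost}, for every $m\geq1$ there is a symmetric fiid $2$-colouring $\sigma^m$, with law $\mu^m$, such that $\PP[g_m(\sigma^m,o)>0]<1/m$. Let $\mu$ be a limit of this sequence, as in Lemma \ref{lem:limit}, and let $\sigma$ be a sample of $\mu$. It is symmetric. Since $g_r\leq g_m$ for $m\geq r$, we have $\PP[g_r(\sigma,o)>0]=0$ for every $r$. So $\sigma$ is a covariant ground state.

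\begin{proof}[Proof of Theorem \ref{thm:network}]
By Proposition \ref{prop:boundary}, the root has a neighbour of the other colour in $\sigma$ with probability at least $\kappa$. So the event that $\mu_N$ gives positive mass to the non-constant colourings has positive probability. It does not depend on the root, so it has probability one by ergodicity. Conditioning each $\mu_N$ on the non-constant colourings gives the required covariant ground state.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transitive}]
The bound of Proposition \ref{prop:gap} passes to the limit, and this is the stated inequality.

Let $\sigma$ and $\sigma'$ be samples of $\mu_N$ which are independent given $N$, and put $t_x=(-1)^{\sigma_x+\sigma'_x}$. The measure $\mu_N\otimes\mu_N$ is the weak limit of $\bar\mu^m_N\otimes\bar\mu^m_N$, and the latter is a convex combination of measures $\mu^i_N\otimes\mu^j_N$. The sum of two conditionally independent symmetric fiid colourings is again a symmetric fiid. So Proposition \ref{prop:gap} gives $\EE[t_ot_{X_{2n}}]\leq\rho^{2n}$. Sending the signed mass $p_n(x,z)\,t_x\,(P^nt)(z)$ from $x$ to $z$, we find
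\[
\rho^{2n}\geq\EE[t_ot_{X_{2n}}]=\EE\left[(P^nt)(o)^2\right]\geq\PP[\sigma=\sigma'].
\]
As $\rho<1$, it follows that $\PP[\sigma=\sigma']=0$. In other words, $\mu_N$ almost surely has no atoms. In particular $\sigma$ is almost surely non-constant. The ground states of $N$ form an uncountable closed subset of a Cantor space, so there are a continuum of them.
\end{proof}

\subsection{The amenable case}

The converse comes from comparing volume with surface, as in \cite{WW}. In the second part we first enlarge the test set so that its boundary avoids the large couplings, which removes the need for a moment assumption.

\begin{theorem}\label{thm:amenable}
Every covariant ground state is almost surely constant in each of the following cases.
\begin{enumerate}
\item $(N,o)$ is an amenable URN with positive integrable couplings.
\item $N$ is an amenable transitive graph with iid positive couplings.
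\end{enumerate}
\end{theorem}

\begin{proof}
Let $\sigma$ be a ground state and $K$ a finite set of vertices. Comparing $\sigma$ with the colouring which is $0$ on $K$ and agrees with $\sigma$ elsewhere, we get
\begin{equation}\label{eq:surface}
\sum_{x\in K}e(\sigma,x)\leq\sum_{xy\in\partial K}J_{xy}.
\end{equation}
Since the couplings are positive and the graph is connected, it is enough to prove that $\En(\sigma)=0$ for every covariant ground state.

In case (1), take a covariant partition into finite sets, independent of $\sigma$ given $N$, and let $K(x)$ be the part containing $x$. By the Mass Transport Principle, averaging a covariant function of the vertices over each part does not change its expectation at the root. So \eqref{eq:surface} implies
\[
\En(\sigma)\leq\EE\sum_{y\sim o,\ y\notin K(o)}J_{oy}.
\]
By amenability and integrability, the right hand side can be made arbitrarily small.

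In case (2), let $d$ be the degree and choose $M$ such that each coupling exceeds $M$ with probability at most $1/(2d)$. Consider the components of the subgraph of edges whose coupling exceeds $M$. By counting paths, the component of a given vertex has expected size at most $2$. For a finite set $F$, let $K$ be the union of the components which meet $F$. It is almost surely finite, and every edge of $\partial K$ has coupling at most $M$. Each vertex of $K\setminus F$ lies in the component of the outer end of an edge of $\partial F$. Hence $\EE|K\setminus F|\leq2|\partial F|$ and $\EE|\partial K|\leq(1+2d)|\partial F|$. The joint law of $J$ and $\sigma$ is $\Aut(G)$-invariant, so taking expectations in \eqref{eq:surface} gives
\[
|F|\,\En(\sigma)\leq M(1+2d)|\partial F|.
\]
By amenability, $\En(\sigma)=0$.
\end{proof}

\section{A converse to Raoufi's theorem}\label{sec:gibbs}

In this section $G$ is an infinite transitive graph of degree $d$, all couplings equal one, and we write configurations as spins $s\in\{-1,1\}^V$. Fix $\beta\in[0,\infty)$ and put
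\[
\gamma_v(a\mid s)=\frac{\exp\left(\beta a\sum_{u\sim v}s_u\right)}{2\cosh\left(\beta\sum_{u\sim v}s_u\right)},\qquad a\in\{-1,1\}.
\]
A probability measure is a \emph{Gibbs state} if, for every $v$, the conditional law of $s_v$ given all other spins is $\gamma_v(\cdot\mid s)$. This is equivalent to the usual definition with finite sets of vertices \cite[Theorem 1.33]{Geo}. We write $\mu^+$ and $\mu^-$ for the plus and minus states. The magnetisation $m(\beta)=\int s_o\,d\mu^+$ is positive for $\beta>\beta_c(G)$.

The graph $G$ is \emph{sofic} if there are finite graphs $G_k$ such that, for every $R$, the proportion of vertices of $G_k$ whose $R$-ball is isomorphic to $B_R(o)$ as a rooted graph tends to one. Sofic graphs are unimodular \cite{AL}. After deleting the edges at vertices of larger degree, we may assume that all degrees in $G_k$ are at most $d$.

\begin{theorem}\label{thm:gibbs}
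Let $G$ be sofic. For every $\beta\in[0,\infty)$ there is an $\Aut(G)$-invariant Gibbs state, symmetric under $s\mapsto-s$, which satisfies $\EE[s_os_{X_n}]\leq\rho^n$ for all $n$.
\end{theorem}

\begin{corollary}\label{cor:raoufi}
Let $G$ be sofic and $\beta_c(G)<\beta<\infty$. All $\Aut(G)$-invariant Gibbs states are convex combinations of $\mu^+$ and $\mu^-$ if and only if $G$ is amenable.
\end{corollary}

\begin{proof}
If $G$ is amenable, this is \cite[Theorem 1]{Rao}. By the FKG inequality, every convex combination of $\mu^+$ and $\mu^-$ satisfies $\EE[s_xs_y]\geq m(\beta)^2>0$ for all $x$ and $y$. If $G$ is nonamenable then $\rho<1$, so the state of Theorem \ref{thm:gibbs} is not such a combination.
\end{proof}

To prove the theorem we run a heat bath dynamics from independent uniform spins. That such a dynamics approaches the set of Gibbs states was shown by Holley \cite{Hol} on $\ZZ^d$, and by Shriver \cite{Shr} for groups approximated by finite actions. We give a short version of their argument in the form we need.

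Let $D(\cdot\,\|\,\cdot)$ denote relative entropy. For a probability measure $\mu$ on the spins of any graph, a vertex $v$ and $r\geq1$, define the \emph{defect}
\[
\delta_r(\mu,v)=\int D\Bigl(\mu\bigl(s_v\in\cdot\mid s|_{B_r(v)\setminus\{v\}}\bigr)\,\Big\|\,\gamma_v(\cdot\mid s)\Bigr)\,d\mu(s).
\]
Since $\gamma_v$ depends only on the neighbours of $v$, convexity of relative entropy shows that conditioning on more spins can only increase this integral. In particular $\delta_r$ is non-decreasing in $r$. It is weakly continuous in $\mu$, being the integral of $-\log\gamma_v(s_v\mid s)$ minus a conditional entropy of finitely many spins.

\begin{lemma}\label{lem:defect}
Let $G$ be sofic. For every $r\geq1$ and $\eps>0$ there is a symmetric fiid on $G$ whose law $\mu$ satisfies $\delta_r(\mu,o)<\eps$.
\end{lemma}

\begin{proof}
On any graph of degree at most $d$, consider the following Markov chain. It starts from independent uniform spins. At each step we draw fresh iid labels, let $I$ be the set of vertices $v$ whose label is the smallest in $B_r(v)$, and resample the spins in $I$ independently from the laws $\gamma_v$. Note that $B_r(v)\cap I=\{v\}$ for $v\in I$. The state at time $t$ is a symmetric fiid, and its law on $B_r(v)$ is determined by the rooted graph $B_{(t+1)r}(v)$.

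First run the chain on a finite graph with $n$ vertices. Let $\nu_t$ be its law at time $t$, and let $\pi$ be the Gibbs measure. Fix a value of $I$, and let $\nu_t^I$ be the result of resampling $I$. Under $\pi$, the spins in $I$ are conditionally independent given the others, with laws $\gamma_v$. The chain rule gives
\[
D(\nu_t\|\pi)-D(\nu_t^I\|\pi)=\int D\Bigl(\nu_t\bigl(s|_I\in\cdot\mid s|_{I^c}\bigr)\,\Big\|\,\bigotimes_{v\in I}\gamma_v(\cdot\mid s)\Bigr)d\nu_t(s)\geq\sum_{v\in I}\delta_r(\nu_t,v).
\]
For the inequality we used that relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals, and that $I^c$ contains $B_r(v)\setminus\{v\}$. Now $\nu_{t+1}$ is the average of $\nu_t^I$ over $I$. By convexity,
\[
D(\nu_t\|\pi)-D(\nu_{t+1}\|\pi)\geq\sum_v\frac{\delta_r(\nu_t,v)}{|B_r(v)|}.
\]
There are at most $dn/2$ edges, so the partition function is at most $2^ne^{\beta dn/2}$, and $D(\nu_0\|\pi)\leq\beta dn/2$. Hence for every $T$,
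\[
\sum_{t<T}\frac1n\sum_v\frac{\delta_r(\nu_t,v)}{|B_r(v)|}\leq\frac{\beta d}{2}.
\]

Apply this to $G_k$, and let $\mu_t$ be the law at time $t$ of the chain on $G$. If the ball of radius $(T+1)r$ about $v$ is isomorphic to the one in $G$, then $\delta_r(\nu_t,v)=\delta_r(\mu_t,o)$ for $t<T$. The remaining terms are non-negative. Letting $k\to\infty$, we obtain
\[
\sum_{t<T}\delta_r(\mu_t,o)\leq\frac{\beta d}{2}|B_r(o)|.
\]
Since $T$ is arbitrary, $\delta_r(\mu_t,o)<\eps$ for some $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
For each $r$, let $\mu^r$ be given by Lemma \ref{lem:defect} with $\eps=1/r$, and let $\mu$ be a weak limit point of $(\mu^r)_r$. It is invariant and symmetric, and it satisfies the correlation bound by Proposition \ref{prop:gap}. By monotonicity and continuity of the defect, $\delta_r(\mu,o)=0$ for every $r$. So the conditional law of $s_o$ given the other spins in $B_r(o)$ is $\gamma_o(\cdot\mid s)$ for every $r$. By martingale convergence the same is true given all other spins, and by invariance it is true at every vertex.
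\end{proof}

\section{Connected ground states on Property (T) groups}\label{sec:kazhdan}

Let $\Gamma$ be an infinite group with Property (T), and let $G$ be its Cayley graph with respect to a finite generating set. In this section, invariance and ergodicity refer to the action of $\Gamma$. A \emph{cluster} of a colouring is a connected component of one of its colour classes. Theorem \ref{thm:kazhdan.intro} is the case $J\equiv1$ of the following.

\begin{theorem}\label{thm:kazhdan}
Let $J$ be positive integrable couplings on $G$ with an ergodic invariant law, and let $q\geq2$. There is a random $q$-colouring $\sigma$ such that $(J,\sigma)$ is invariant and ergodic, each colour has probability $1/q$ at the root, and almost surely $\sigma$ is a ground state with exactly one cluster of each colour.
\end{theorem}

Let us describe the proof informally. We take a colouring of least mean energy among the symmetric ergodic ones. Rotating the colours of some of its clusters can merge them with their neighbours, and never creates a new bichromatic edge. We show that this can be done without losing symmetry or ergodicity, unless there are exactly $q$ clusters.

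\subsection{Optimal symmetric colourings}

We use Property (T) only through the following result.

\begin{theorem}[Glasner--Weiss \cite{GW}]
If a group with Property (T) acts by homeomorphisms on a compact metrisable space, then the ergodic invariant probability measures form a weakly closed set.
\end{theorem}

Let $\Cl$ be the set of ergodic invariant probability measures on $[0,\infty]^E\times(\ZZ/q\ZZ)^\Gamma$ whose first marginal is the law of $J$, and which are invariant under $(J,\sigma)\mapsto(J,\sigma+1)$. We write $\sigma\in\Cl$ when the law of $(J,\sigma)$ belongs to $\Cl$. For such a $\sigma$, each colour has probability $1/q$ at the root.

\begin{definition}
A colouring $\sigma\in\Cl$ is \emph{optimal} if it minimises $\En$ over $\Cl$.
\end{definition}

This is the analogue of the Kazhdan-optimal partitions of \cite{GJM}, with symmetry in place of their constraint on densities.

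\begin{proposition}\label{prop:optimal}
Optimal colourings exist, and they are almost surely ground states.
\end{proposition}

\begin{proof}
The product of an ergodic action with a Bernoulli shift is ergodic. So $\Cl$ contains the uniform iid colouring independent of $J$. It is compact by the Glasner--Weiss Theorem. Since the law of $J$ is fixed and integrable, $\En$ is the uniform limit on $\Cl$ of the continuous functions obtained by replacing $J$ with $\min\{J,M\}$. It therefore attains its minimum.

Let $\sigma$ be optimal. The proof of Lemma \ref{lem:improve} applies to invariant pairs $(J,\sigma)$, since the Mass Transport Principle holds for them. The pair $(J,\Phi_r(\sigma,U))$ is a factor of the product of $(J,\sigma)$ with a Bernoulli shift, and $\Phi_r$ commutes with the rotation of colours. So $\Phi_r(\sigma,U)\in\Cl$, and optimality forces $g_r(\sigma,o)=0$ almost surely, for every $r$.
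\end{proof}

\subsection{Clusters of optimal colourings}

We will use the following observation three times. Suppose that the clusters of an invariant colouring are grouped, in an invariant way, into at least two blocks. Recolour at random so that each cluster stays monochromatic, and so that any two vertices in different blocks get the same colour with conditional probability $1/q$. Monochromatic edges remain monochromatic. Edges between different blocks join different clusters, so they were bichromatic before. Such edges exist because $G$ is connected, and by invariance one of them meets the root with positive probability. Since the couplings are positive,
\begin{equation}\label{eq:merge}
\text{the recolouring strictly decreases the mean energy.}
\end{equation}

\begin{proposition}\label{prop:finite}
An optimal colouring almost surely has finitely many clusters.
\end{proposition}

\begin{proof}
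Let $\sigma$ be optimal. By a \emph{selection} we mean a measurable equivariant map, defined almost surely, which assigns to $(J,\sigma)$ a non-empty finite set of clusters.

Suppose that there is no selection. Then there are almost surely infinitely many clusters. Let $\sigma'$ be obtained by giving each cluster an independent uniform colour. We claim that $(J,\sigma,\sigma')$ is ergodic; compare \cite{LS,HP,GJM}. Let $f$ be a bounded invariant function of this triple. Given $(J,\sigma)$, it is a function of the independent new colours, which are indexed by the clusters. Its weights, as in Section \ref{subsec:hoeffding}, are an equivariant summable function on the clusters. Their sum is $\Var(f\mid J,\sigma)$, which is constant by ergodicity. If it were positive, the clusters of largest weight would form a selection. So $f$ is almost surely a function of $(J,\sigma)$, and hence constant. This proves the claim. It follows that $\sigma'\in\Cl$. By \eqref{eq:merge}, with each cluster as a block, $\En(\sigma')<\En(\sigma)$. This contradicts optimality.

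So there is a selection $A$. The colourings $\sigma+j$ have the same clusters as $\sigma$, and the same joint law with $J$. Replacing $A(J,\sigma)$ by $\bigcup_jA(J,\sigma+j)$, we may assume that $A(J,\sigma+1)=A(J,\sigma)$. Suppose that some cluster is not selected. By ergodicity this happens almost surely. For $j\in\ZZ/q\ZZ$, let $\sigma^{(j)}$ be obtained by adding $j$ to the colour of each selected cluster. It is an equivariant function of $(J,\sigma)$ which commutes with the rotation of colours, so $\sigma^{(j)}\in\Cl$. Apply \eqref{eq:merge} with a uniform $j$, the two blocks being the selected and the unselected clusters. We find that $\En(\sigma^{(j)})<\En(\sigma)$ for some $j$, which is again a contradiction. Hence every cluster is selected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kazhdan}]
Let $\sigma$ be optimal. By Proposition \ref{prop:optimal} it is a ground state. By Proposition \ref{prop:finite}, ergodicity and symmetry, there is $k\geq1$ such that almost surely each colour has exactly $k$ clusters. Suppose that $k\geq2$.

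Number the clusters of each colour from $1$ to $k$, uniformly and independently for different colours. This defines an invariant labelling
\[
\tau\colon\Gamma\to L:=\ZZ/q\ZZ\times\{1,\dots,k\},
\]
whose first coordinate is $\sigma$ and whose fibres are the clusters. The law of $(J,\tau)$ is invariant under the group $W=\Sym(k)^q$ of renumberings, and under the permutation $R$ of $L$ which adds one to the first coordinate. All of these commute with $\Gamma$.

An event which is invariant under both $\Gamma$ and $W$ is determined by $(J,\sigma)$, so it is trivial. Consequently, the $W$-translates of any non-null $\Gamma$-invariant event cover almost everything. The $\sigma$-algebra of $\Gamma$-invariant events is therefore finite modulo null sets, and $W$ permutes its atoms transitively. Let $\nu$ be the law of $(J,\tau)$ conditioned on one atom. It is ergodic. Its $(J,\sigma)$-marginal is invariant and absolutely continuous with respect to the original ergodic law, so the two are equal. As $R$ permutes the atoms, there is $w\in W$ such that $\pi=wR$ preserves $\nu$.

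The permutation $\pi$ of $L$ adds one to the first coordinate, so the length of each of its cycles is divisible by $q$. If $\pi$ has at least two cycles, put $\theta=\pi$. Otherwise $\pi$ is a single cycle of length $kq$, and we put $\theta=\pi^k$, which has $k$ cycles of length $q$. In both cases $\theta$ preserves $\nu$, has at least two cycles, and all its cycle lengths are divisible by $q$.

Consider the maps $c\colon L\to\ZZ/q\ZZ$ with $c\circ\theta=c+1$. Such a map is specified by choosing freely its value at one point of each cycle. Under $\nu$, the pair $(J,c\circ\tau)$ is ergodic. It is also symmetric, since $c\circ\tau+1=c\circ\theta\circ\tau$. Thus $c\circ\tau\in\Cl$. Now choose $c$ uniformly, and apply \eqref{eq:merge} with the cycles of $\theta$ as blocks. We obtain $\En(c\circ\tau)<\En(\sigma)$ for some $c$. This contradicts optimality, so $k=1$.
\end{proof}

\begin{remark}
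Nonamenability is not enough for Theorem \ref{thm:kazhdan}. A partition of a tree into $q$ connected sets has exactly $q-1$ bichromatic edges, whereas an invariant random set of edges in the Cayley graph of a free group is almost surely empty or infinite.
\end{remark}

\end{document}
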